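\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\setlength\parskip{4pt}

\title[Higher order asymptotics at branch points]{Higher order asymptotics at branch points of\\ Dirichlet energy minimizing multi-valued functions}
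\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krummel and Wickramasekera found the leading term of a Dirichlet energy minimizing $q$-valued function of $n$ variables at $\cH^{n-2}$ a.e.\ singular point, and showed that the remainder is smaller by some positive power of the radius. We show that, for every $q$, the expansion has a second term, of a degree determined by the first. As a consequence we find the best exponent $\mu_q$ in their theorem, which is asymptotic to $4/q^2$, and we show that the singular set is $C^{1,\mu_q}$-rectifiable. For $q=2$ we obtain an expansion to all orders at $\cH^{n-2}$ a.e.\ singular point, and $C^\infty$-rectifiability of the singular set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns the terms that follow the leading one in the asymptotic expansion, at a branch point, of a locally Dirichlet energy minimizing function $u:\Omega\to\A_q(\R^m)$. We call such a function a \emph{minimizer}. Here $q\ge2$, $\Omega\subset\R^n$ is a domain, and $\A_q(\R^m)$ is the space of unordered $q$-tuples of points of $\R^m$ with its usual metric $\G$. We assume $n\ge3$; the planar case follows by adding a variable.

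\subsection{The work of Almgren and of Krummel and Wickramasekera}
A point is regular for $u$ if near it $u$ consists of $q$ harmonic functions, any two of which are identical or nowhere equal. The other points form the singular set $\Sigma_u$, which contains the branch set. Almgren \cite{Alm} (see also \cite{DS}) proved that $u$ is H\"older continuous and that $\dim_{\cH}\Sigma_u\le n-2$. Let $h$ be the average of the values of $u$, which is harmonic, let $u_f=u-h$, and let $\Sigma_{u,q}$ be the set of singular points at which all $q$ values coincide. Near any other point $u$ is either regular or a sum of minimizers with fewer values, so it suffices to study $\Sigma_{u,q}$.

Krummel and Wickramasekera \cite[Theorems A and 5.7]{KW2} proved that $\Sigma_{u,q}$ is countably $(n-2)$-rectifiable, and that at $\cH^{n-2}$ a.e.\ $Z\in\Sigma_{u,q}$ there is a nonzero \emph{tangent function} $\varphi^{(Z)}$, homogeneous of degree $\alpha$ equal to the frequency of $u_f$ at $Z$, such that
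\begin{equation}\label{KW}
\rho^{-n}\int_{B_\rho}\G\big(u_f(Z+X),\varphi^{(Z)}(X)\big)^2\,dX\le C_Z\,\rho^{2\alpha+2\mu_Z}
\end{equation}
for small $\rho$. The exponent $\mu_Z>0$ comes from compactness and hole-filling arguments and is not specified. The function $\varphi=\varphi^{(Z)}$ is a \emph{cylindrical} minimizer. This means that in suitable orthonormal coordinates $X=(x,y)\in\R^2\times\R^{n-2}$, with $z=x_1+ix_2=re^{i\theta}$,
\[
\varphi=\sum_j m_j\varphi_j .
\]
Here $\alpha=k_0/q_0$ in lowest terms, the $m_j$ are positive integers, and the $\varphi_j$ are distinct. Each $\varphi_j$ is either a $q_0$-valued function $\Re(c_jz^\alpha)$ with $c_j\in\C^m\setminus\{0\}$, or the single-valued zero function. We put $q_j=q_0$ in the first case and $q_j=1$ in the second. Off the \emph{axis} $\{x=0\}$ the graphs of the $\varphi_j$ are embedded and disjoint.

\subsection{The present work}
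Let $M_j$ be the $q_j$-fold cover of $\{x\neq0\}$, so that $\varphi$ is a single-valued function on the disjoint union $M$ of the $M_j$. A \emph{function over $\varphi$} is a collection $w=(w_j)$ of continuous maps $w_j:M_j\to\A_{m_j}(\R^m)$, possibly defined only over a subdomain. Adding the values of $w$ to the corresponding values of $\varphi$ gives a $q$-valued function, denoted $\varphi+w$. Set
\begin{equation}\label{beta}
\beta(\varphi)=\min\Big\{\frac{k}{s\,q_j}\ :\ j\text{ arbitrary},\ k,s\in\mathbb N,\ 1\le s\le m_j,\ \frac{k}{s\,q_j}>\alpha\Big\}.
\end{equation}
Then $\beta(\varphi)\le\alpha+1/q_0$, and $\beta(\varphi)=\alpha+1$ only if $q_0=1$ and all $m_j=1$.

\medskip
\noindent\textbf{Theorem A.} \emph{Let $u$ be a $q$-valued minimizer. For $\cH^{n-2}$ a.e.\ $Z\in\Sigma_{u,q}$ there is a unique function $\psi^{(Z)}$ over $\varphi^{(Z)}$, homogeneous of degree $\beta=\beta(\varphi^{(Z)})$ and possibly zero, such that
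\[
\rho^{-n}\int_{B_\rho}\G\big(u_f(Z+X),(\varphi^{(Z)}+\psi^{(Z)})(X)\big)^2\,dX=o(\rho^{2\beta})\qquad\text{as }\rho\to0 .
\]
If $\beta<\alpha+1$, every branch of $\psi^{(Z)}$ has the form $\Re(cz^\beta)$ with $c\in\C^m$. If $\beta=\alpha+1$, the branches are harmonic polynomials.}

\medskip
Thus \eqref{KW} holds with $\mu_Z=\beta-\alpha$. Put $\mu_2=1$, and for $q\ge3$ put
\[
\frac1{\mu_q}=\max\Big(\{q\}\cup\{ab:\ a,b\text{ coprime positive integers},\ a+b\le q\}\Big).
\]
For $q=3,\dots,8$ the values of $1/\mu_q$ are $3,4,6,6,12,15$, and $q^2\mu_q\to4$.

\medskip
\noindent\textbf{Corollary.} \emph{The estimate \eqref{KW} holds with $\mu_Z=\mu_q$ at $\cH^{n-2}$ a.e.\ $Z\in\Sigma_{u,q}$. For every $q\ge2$, $n\ge3$ and $m\ge2$, this statement is false for any larger exponent.}

\medskip
For two-valued functions the expansion continues indefinitely.

\medskip
\noindent\textbf{Theorem B.} \emph{Let $u$ be a two-valued minimizer. For $\cH^{n-2}$ a.e.\ $Z\in\Sigma_u$ there are $C^\infty$ functions $\zeta:\R^n\to\C$ and $a:\R^n\to\C^m$, with $\zeta(Z)=0$, $D\zeta(Z)$ of rank two, $a(Z)\neq0$ and $a(Z)\cdot a(Z)=0$, such that for every $N$
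\[
\G\Big(u(X),\ \llbracket h+\Re(a\zeta^\alpha)\rrbracket(X)+\llbracket h-\Re(a\zeta^\alpha)\rrbracket(X)\Big)=O(|X-Z|^N).
\]}

\noindent\textbf{Theorem C.} \emph{Up to an $\cH^{n-2}$ null set, the singular set of a $q$-valued minimizer is contained in countably many $(n-2)$-dimensional submanifolds of class $C^{1,\mu_q}$. If $q=2$, they can be taken of class $C^\infty$.}

\medskip
The natural final statement would be an expansion to all orders for every $q$. We do not prove this: for $q\ge3$ our result stops at the second term. Also, as in \cite{KW2}, we show only that the exceptional sets are $\cH^{n-2}$ null, and we do not assert that $\Sigma_u$ is a submanifold near the good points.

\subsection{Other related work}
The case $q=2$ of \eqref{KW} is in \cite{KW1} and the planar case is in \cite{DS}. The method of \cite{KW1,KW2} builds on Simon \cite{Sim93} and Wickramasekera \cite{Wic}. Rectifiability, with a Minkowski bound for $\Sigma_{u,q}$, was proved by another method in \cite{DMSV}. Analogues of \eqref{KW} for area minimizing currents are in \cite{KW3}.

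For $q=2$, Krummel \cite{Kru} proved that the branch set is real analytic near points where the frequency has a local minimum along it. These points form a relatively open dense subset, and \cite{Kru} leaves open whether its complement is null. See \cite{LPZ} for related work on $\mathbb Z_2$-harmonic spinors. Stanbury \cite{Sta} showed that the derivative of a $q$-valued $C^1$ harmonic function is a minimizer with the same branch set, so Theorem~C applies to those branch sets too. Higher order expansions at most free boundary points of obstacle and thin obstacle problems were obtained by Figalli and Serra \cite{FiS}, Franceschini and Serra \cite{FrS}, and Franceschini and Zato\'n \cite{FZ}. Our statements are modelled on theirs.

\section{An outline of the method}

The points of a given frequency may form a Cantor set $K$ of positive measure, and in its gaps $u$ may branch in an uncontrolled way. Both proofs have to show that the gaps have little effect at a typical point of $K$.

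\noindent{\bf Step 1} (Sections \ref{sec:blow} and \ref{sec:decay}). Away from the gaps we write $u=\varphi+w$. Starting from the estimates of \cite{KW2}, and working on a set where the multiplicities $m_j$ are constant, we show that blow-ups of $w$ vanish to order $\beta$. This gives \eqref{KW} for each $\mu_Z<\beta-\alpha$.

\noindent{\bf Step 2} (Section \ref{sec:I}). To reach the endpoint and the second term, we measure by a density $\cP$ how far the average-free part of $w$ is from being cylindrical of degree $\beta$. We show that $\cP$ is the divergence of a field which is itself controlled by $\cP$. It follows that $\cP$, suitably normalized, is integrable over a sawtooth region above $K$. Green's formula then shows that the coefficients of $z^\beta$ in $w$ converge. The use of sawtooth regions and Marcinkiewicz sums comes from the classical local Fatou theory \cite{Ste}.

\noindent{\bf Step 3} (Sections \ref{sec:II} and \ref{sec:excess}). For $q=2$ we compare $u$ with exact solutions branched along curved analytic submanifolds. Each of them is the image of $\varphi$ under a linear map depending smoothly on $X$, and is therefore fixed by a one-parameter group of deformations. Stationarity of $u$ under this group gives an energy estimate, and from it we get excess decay of any order. For $q\ge3$, solutions such as $z^{7/3}+z^{8/3}$ are not of this form, which is why this step is restricted to $q=2$.

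\section{Preliminaries}

\subsection{Notation and standard facts}
Let $d=n-2$, let $B_\rho$ be the ball about the origin, and let $\mathbb H=\{(r,y):r>0,\ y\in\R^d\}$, with gradient $\nabla$. The product $c\cdot c'$ on $\C^m$ is bilinear. Quadratic expressions in a multi-valued function are summed over its values, and single-valued functions on $M_j$ are counted $m_j$ times. Subscripts $a$ and $f$ denote the average and the average-free part; for a function over $\varphi$ they are taken on each $M_j$. From now on $u$ is a nonzero average-free minimizer.

We use the following facts about minimizers $v$ (\cite{Alm}, \cite{DS}, \cite[Sections 3, 4 and Appendix]{KW2}).
\begin{itemize}
\item[(F1)] $v_a$ is harmonic, and subtracting a harmonic function from all values preserves minimality.
\item[(F2)] $\sup_{B_{\rho/2}}|v|^2+\rho^{2-n}\int_{B_{\rho/2}}|Dv|^2\le C\rho^{-n}\int_{B_\rho}|v|^2$.
\item[(F3)] An $L^2$ bounded sequence of minimizers subconverges locally uniformly to a minimizer, and quadratic expressions in $(v,Dv)$ converge in $L^1_{\rm loc}$.
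\item[(F4)] $\dim_{\cH}\Sigma_v\le n-2$, and $v$ vanishes identically if it vanishes on an open set.
\end{itemize}
Minimizers satisfy, for all test functions $\zeta$, $\zeta^j$,
\begin{equation}\label{var}
\int|Dv|^2\zeta+v\cdot D_iv\,D_i\zeta=0,\qquad
\int\big(D_iv\cdot D_jv-\tfrac12|Dv|^2\delta_{ij}\big)D_i\zeta^j=0 .
\end{equation}

We also use two consequences of separation of variables. First, a finite energy harmonic function on the $k$-fold cover of $B_\rho\cap\{r>0\}$ is a sum of homogeneous ones, with degrees in $\frac1k\mathbb Z$, which are orthogonal on each $B_s$. It can be written as
\begin{equation}\label{sep}
\sum_{0\le\nu\in\frac1k\mathbb Z}\Re\big(z^\nu P_\nu(r^2,y)\big),
\end{equation}
where $P_\nu$ is analytic and is determined by $P_\nu(0,\cdot)$, and $P_0$ is real. Second, a finite energy weak solution of $\Div(r^{2\alpha-1}\nabla\Lambda)=0$ on a half-ball of $\mathbb H$, with the Neumann condition on $\{r=0\}$, is an orthogonal sum of homogeneous solutions which are polynomials in $(r^2,y)$; cf.\ \cite{CSS}.

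\subsection{The estimates of Krummel and Wickramasekera}
Besides rectifiability and \eqref{KW}, we need three results of \cite{KW2}. Let $\varphi_*$ be a nonzero average-free cylindrical minimizer of degree $\alpha$. There are $\e,\delta,\mu,C>0$ with the following properties. Let $v$ be an average-free minimizer on $B_1$ with frequency at least $\alpha$ at $0$, and let $\varphi$ be cylindrical of degree $\alpha$. Suppose both are within $\e$ of $\varphi_*$ in $L^2(B_1)$, and let $E=\|\G(v,\varphi)\|_{L^2(B_1)}$.
\begin{itemize}
\item[(K1)] \cite[Theorem 7.2]{KW2} $\int_{B_{1/2}}|D_yv|^2\le CE^2$, where $y$ is the variable along the axis of $\varphi$.
\item[(K2)] \cite[Lemma 8.2]{KW2} If $v$ has frequency at least $\alpha$ at $Z\in B_{1/2}$, then $Z$ is within $CE$ of the axis of $\varphi$, and $\|\G(v,\varphi(\cdot-Z))\|_{L^2(B_1)}\le CE$.
\item[(K3)] \cite[Lemma 5.6, iterated as in the proof of Lemma 13.1]{KW2} Suppose that, for every $s\le1$, each point of the axis of $\varphi_*$ in $B_{s/2}$ is within $\delta s$ of a point of frequency at least $\alpha$. Then there is a cylindrical $\varphi'$ of degree $\alpha$ with $\|\G(\varphi',\varphi)\|_{L^2(B_1)}\le CE$ and $\|\G(v,\varphi')\|_{L^2(B_s)}\le Cs^{n/2+\alpha+\mu}E$ for $s\le1$.
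\end{itemize}

Where $\varphi^{(Z)}$ exists, let $S_Z$ be its axis and let
\[
E(Z,\rho)=\rho^{-n/2-\alpha}\,\|\G(u(Z+\cdot),\varphi^{(Z)})\|_{L^2(B_\rho)} .
\]

\begin{definition}
A compact set $K\subset\Sigma_{u,q}$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(a)] The functions $\varphi^{(Z)}$, $Z\in K$, depend continuously on $Z$ and have the same $\alpha$, $m_j$ and $q_j$.
\item[(b)] $K$ lies in a $C^1$ graph of small slope over a $d$-plane, whose tangent plane at $Z\in K$ is $S_Z$.
\item[(c)] There are $\mu\in(0,1)$ and $\rho_0,C>0$ such that, for $Z,Z'\in K$, $\rho\le\rho_0$, $|Z-Z'|<\rho/2$ and $s\le\rho/4$, we have $E(Z,\rho)\le C\rho^\mu$ and
\begin{gather}
\rho^{-1}\dist(Z',Z+S_Z)+\|\G(\varphi^{(Z')},\varphi^{(Z)})\|_{L^2(B_1)}\le CE(Z,\rho),\label{ad1}\\
E(Z',s)\le C(s/\rho)^\mu E(Z,\rho).\label{ad2}
\end{gather}
\end{itemize}
A \emph{core} of $K$ is a compact subset on which the $d$-dimensional density ratios of $K$ tend to $1$ uniformly.
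\end{definition}

Compact subsets of admissible sets are admissible. By Egorov's theorem, countably many cores cover almost all of $K$. The numbers $\beta$ and $\sigma=\beta-\alpha$ are constant on $K$. Constants below may depend on $u$ and $K$.

\begin{lemma}\label{lem:adm}
Countably many admissible sets cover $\cH^d$ almost all of $\Sigma_{u,q}$.
\end{lemma}

\begin{proof}
Use rectifiability, \eqref{KW}, and the theorems of Lusin and Egorov. They let us cover almost all of $\Sigma_{u,q}$ by countably many compact subsets $K_0$ of $C^1$ graphs on which (a) holds, $E(Z,\rho)\le C\rho^\mu$, and all $\varphi^{(Z)}$ are as close as we require to one of them, $\varphi_*$. Since $u$ vanishes on $K_0$ and $\varphi^{(Z)}$ vanishes only on $S_Z$, the tangent plane at a density point $Z$ is $S_Z$. Let $K$ be a core of $K_0$. The hypothesis of (K3) holds at all points of $K$ below some fixed scale. Now apply (K2) at $Z$ at scale $\rho$, and then (K3) at $Z'$ at scale $\rho/4$, both with $\varphi=\varphi^{(Z)}$.
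\end{proof}

\section{Graphical representation and blow-ups}\label{sec:blow}

Let $K$ be admissible. By \emph{coordinates at $Z$} we mean coordinates with origin $Z$ in which $S_Z=\{x=0\}$.

\begin{lemma}\label{lem:graph}
For $\tau\in(0,1)$ there are $\e,C>0$ such that the following holds. Use coordinates at $Z\in K$, and put $\varphi=\varphi^{(Z)}$ and $E=E(Z,\rho)$, where $\rho\le\rho_0$. Let $Z'=(\xi,y')\in K\cap B_{\rho/2}$, $s\le\rho/4$ and $\rho E\le\e s$. Then on $B_{s/2}(Z')\cap\{r>\tau s\}$ we have $u=\varphi+w$, where $w$ is locally minimizing and
\[
|w-\lambda|\le CE(s/\rho)^\mu s^\alpha+C\rho^2E^2s^{\alpha-2},\qquad
\lambda=\big(A(y-y')-\xi\big)\cdot D_x\varphi+\Re(a_jz^\alpha)\ \text{ on }M_j .
\]
The matrix $A$ and the vectors $a_j\in\C^m$ depend only on $Z$ and $Z'$, and $|\xi|/\rho+|A|+|a_j|\le CE$. The values of $w_f$ are the same whether $Z$ or $Z'$ is used as base point.
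\end{lemma}

\begin{proof}
By \eqref{ad2} and (F3), on a slightly larger set the values of $u$ form well separated clusters around the sheets of $\varphi^{(Z')}(\cdot-Z')$. By (F1) and (F2) they are within $CE(s/\rho)^\mu s^\alpha$ of these sheets. Cylindrical functions with given $\alpha,m_j,q_j$ are parametrized by their axes and coefficients. This parametrization is an immersion, because $D_1\varphi$ and $D_2\varphi$ are linearly independent. So by \eqref{ad1} the parameters of $\varphi^{(Z')}$ and $\varphi$ differ by at most $CE$, and Taylor's formula gives $\varphi^{(Z')}(\cdot-Z')=\varphi+\lambda+O(\rho^2E^2s^{\alpha-2})$. Finally, the values of $w_f$ are the deviations of the values of $u$ from the averages of their clusters.
\end{proof}

Let $Z_k$ lie in a core of $K$, let $\rho_k\to0$, and let $E_k\to0$ be positive numbers with $E(Z_k,\rho_k)\le CE_k$. In coordinates at $Z_k$ put $u_k=\rho_k^{-\alpha}u(\rho_k\,\cdot)$ and $\varphi_k=\varphi^{(Z_k)}$. Then $u_k=\varphi_k+w^k$ on sets which exhaust $B_1\cap\{r>0\}$. Along a subsequence, $\varphi_k\to\varphi$ and $w^k/E_k$ converges as in (F3) to a locally minimizing function $w$ over $\varphi$. We call $w$ a \emph{blow-up}.

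Every point of the axis is a limit of rescaled points of $K$. Hence, for large $k$, the set $B_{1/4}\cap\{r<\tau\}$ is covered by $C\tau^{-d}$ balls $B_{3\tau}(Z')$ centred at such points. Since $\int_{B_{4\tau}}|D\varphi|^2\le C\tau^{d+2\alpha}$, it follows from \eqref{ad1} and \eqref{ad2} that the integral of $\G(u_k,\varphi_k)^2$ over each ball is at most $CE_k^2\tau^{d+2\alpha}$. Therefore
\begin{equation}\label{nonconc}
\limsup_{k\to\infty}E_k^{-2}\int_{B_{1/4}\cap\{r<\tau\}}\G(u_k,\varphi_k)^2\le C\tau^{2\alpha}.
\end{equation}
In particular, using \eqref{ad2} again,
\begin{equation}\label{origin}
\int_{B_s}|w|^2=\lim_{k\to\infty}E_k^{-2}\int_{B_s}\G(u_k,\varphi_k)^2\le Cs^{n+2\alpha+2\mu}\qquad(s\le1/4).
\end{equation}
By Lemma \ref{lem:graph}, for every $|y'|\le1/4$ there is a function $\lambda_{y'}$ of the form given there, with bounded parameters, such that
\begin{equation}\label{axis}
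|w-\lambda_{y'}|\le Cr^{\alpha+\mu}\qquad\text{for }|y-y'|\le r\le1/4 .
\end{equation}
If $E(Z_k,R\rho_k)\le C_RE_k$ for every $R$, a diagonal argument gives an \emph{entire} blow-up, which has these properties on every ball.

\section{Sharp decay of the blow-ups}\label{sec:decay}

Let $\mathfrak H^\perp$ be the space of harmonic functions on $M$ which are homogeneous of degree $\beta$, are $O(r^\alpha)$ on $B_1$, and are orthogonal to $D_1\varphi$ and $D_2\varphi$ over every circle $\{(r,y)=\text{const}\}$. Let $\mathfrak H^\top$ be the space of harmonic functions of degree $\beta$ of the form $\Lambda_0\cdot D_x\varphi$, with $\Lambda_0$ a polynomial in $(r^2,y)$. Put $\mathfrak H=\mathfrak H^\perp\oplus\mathfrak H^\top$. If $\sigma<1$, then $\mathfrak H^\top=0$, and by \eqref{sep} the elements of $\mathfrak H^\perp$ have the form $\Re(c_jz^\beta)$. If $\sigma=1$, then $\alpha$ is an integer and the elements of $\mathfrak H$ are polynomials.

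The next two lemmas refine arguments of \cite[Lemma 7.3 and Section 10]{KW2}.

\begin{lemma}\label{lem:avg}
If $w$ is a blow-up, then $w_a$ is, on $B_{1/4}$, an orthogonal sum of homogeneous harmonic functions of degree at least $\beta$. The term of degree $\beta$ lies in $\mathfrak H$.
\end{lemma}

\begin{proof}
Write $w_a=w^\perp+\Lambda(r,y)\cdot D_x\varphi$, with $w^\perp$ orthogonal to $D_1\varphi$ and $D_2\varphi$ over every circle. Both terms are harmonic, since $D_1\varphi$ and $D_2\varphi$ lie in one eigenspace of $\partial_\theta^2$. By \eqref{axis} and interior estimates, $|w^\perp|+r|Dw^\perp|\le Cr^\alpha$ and $|\Lambda|+|\nabla\Lambda|\le C$. So $w^\perp$ has finite energy, and only the modes $\nu\ge\alpha$ occur in its expansion \eqref{sep}.

We claim that $\Lambda$ satisfies the Neumann condition. Let $\zeta(r,y)$ be smooth, supported in $B_{1/4}$, and independent of $r$ near the axis. Use the field $\zeta e_\iota$, $\iota=1,2$, in the second identity of \eqref{var} for $u_k$. For small $\tau$, the integrand on $\{r<\tau\}$ is $D_\iota u_k\cdot D_yu_k\,D_y\zeta$. By (K1) its integral there is at most $CE_k\tau^\alpha$ for large $k$. On $\{r>\tau\}$ substitute $u_k=\varphi_k+w^k$. The terms not containing $w^k$ integrate to zero, since $\varphi_k$ satisfies \eqref{var}. Dividing by $E_k$ and passing to the limit gives
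\[
\int_{r>\tau}D_\iota\varphi\cdot Dw_a\,D\zeta+\Big(\partial_r\varphi\cdot D_\iota w_a-\frac{x_\iota}r\,D\varphi\cdot Dw_a\Big)\partial_r\zeta=O(\tau^\alpha).
\]
Let $V=w_a\cdot D_x\varphi$, a single-valued planar vector field. The field $D_\iota V-(\Div_xV)e_\iota$ is a rotated gradient, so it has no flux through circles. Hence the bracket above may be replaced by $-w_a\cdot\partial_rD_\iota\varphi$. Now integrate in $\theta$, invert the Gram matrix of $D_1\varphi,D_2\varphi$, and let $\tau\to0$. We obtain $\int r^{2\alpha-1}\nabla\Lambda\cdot\nabla\zeta\,dr\,dy=0$, which is the claim.

Thus both parts of $w_a$ are orthogonal sums of homogeneous terms with degrees in $\frac1{q_0}\mathbb Z$. By \eqref{origin} these degrees exceed $\alpha$, so they are at least $\alpha+1/q_0\ge\beta$.
\end{proof}

\begin{lemma}\label{lem:free}
If $w$ is a blow-up, then $s^{-n-2\beta}\int_{B_s}|w_f|^2$ is nondecreasing for $s\le1/4$. If $w$ is entire and this quantity is bounded as $s\to\infty$, then every branch of $w_f$ has the form $\Re(cz^\beta)$.
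\end{lemma}

\begin{proof}
Assume $w_f\not\equiv0$. By \eqref{axis}, $|w_f|\le Cr^{\alpha+\mu}$, so by (F2) the energy of $w_f$ in $\{r<\tau\}$ is $O(\tau^{2\alpha})$. A cutoff argument gives the first identity of \eqref{var} across the axis.

Let $Y$ be on the axis and let $\phi_t(X)=X+t\zeta(X)(X-Y)$, with $\zeta\in C_c^\infty(B_{1/4})$ and $t$ small. This map lifts to $M$. Choose $\chi$ with $0\le\chi\le1$ and $|D\chi|\le C/\tau$, vanishing on $\{r=\tau\}\cap\operatorname{spt}\zeta$ and equal to $1$ outside $B_{1/4}\cap\{\tau/2<r<2\tau\}$. In $u_k$ replace $w_f^k$ by $\chi\,(w_f^k\circ\phi_t)$ for $r>\tau$ and by $\chi w_f^k$ for $\tau/2<r<\tau$. The cluster averages are unchanged, so the energy of $u_k$ changes by the change in the energy of $w^k_f$. Minimality gives, in the limit,
\[
\int|Dw_f|^2\le\int|D(w_f\circ\phi_t)|^2+C\tau^{2\alpha}.
\]
Letting $\tau\to0$, we get the second identity of \eqref{var} for the fields $\zeta\,(X-Y)$. Hence Almgren's frequency function of $w_f$ is monotone at every point $Y$ of the axis. Its limit $\mathfrak n(Y)$ is upper semicontinuous and at least $\alpha+\mu$.

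Suppose for a moment that $v\neq0$ is an entire function with the properties just established, with frequency at least $\gamma$ at every point of the axis, and with $\int_{B_s}|v|^2\le Cs^{n+2\gamma}$ for large $s$. By monotonicity $v$ is homogeneous of degree $\gamma$ about every point of the axis, so it is independent of $y$. By (F4) it is regular off the axis. Its branches therefore have the form $\Re(cz^\gamma)$. A nonzero branch closes up after $s\le m_j$ turns of some $M_j$, so $\gamma sq_j\in\mathbb N$. If $\gamma>\alpha$, this forces $\gamma\ge\beta$.

Now let $Y$ be a point of continuity of $\mathfrak n$. By monotonicity at nearby points of the axis and (F2), the $L^2$ normalized rescalings of $w_f$ about $Y$ are locally bounded by $Cr^\alpha$. So they subconverge, with their energies, across the axis. The limit is a function $v$ as above, with $\gamma=\mathfrak n(Y)$. Thus $\mathfrak n(Y)\ge\beta$. The continuity points of an upper semicontinuous function are dense, so $\mathfrak n\ge\beta$ everywhere. This proves the first assertion. The second follows by taking $v=w_f$ and $\gamma=\beta$.
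\end{proof}

\begin{corollary}\label{cor:eps}
On a core of $K$, the estimate \eqref{ad2} holds with $\sigma-\epsilon$ in place of $\mu$, for every $\epsilon>0$ and some $C=C_\epsilon$.
\end{corollary}

\begin{proof}
By the two lemmas, $s^{-n-2\beta}\int_{B_s}|w|^2$ is nondecreasing for every blow-up. Argue by contradiction using \eqref{origin} with $E_k=E(Z_k,\rho_k)$. We find $C_0=C_0(n,\beta)$ such that, for each $\vartheta<1/4$, the inequality $E(Z,\vartheta\rho)\le C_0\vartheta^\sigma E(Z,\rho)$ holds for all $Z$ in the core and all $\rho\le\rho(\vartheta)$. Choose $C_0\vartheta^\epsilon\le1$ and iterate. Then use \eqref{ad2} to change the centre and to treat the scales above $\rho(\vartheta)$.
\end{proof}

\section{A priori estimates: Part I}\label{sec:I}

\subsection{Estimates on a solid torus}
For $U\Subset\mathbb H$ let $T_U=\{(r,\theta,y):(r,y)\in U,\ \theta\in\R/2\pi q!\,\mathbb Z\}$, with the flat metric. Consider $v:T_U\to\A_s(\R^m)$, $s\le q$, minimizing on every Euclidean ball in $T_U$. By (F4) almost every circle misses $\Sigma_v$. We assume that on almost every circle $v$ consists of $s$ smooth periodic branches $v_1,\dots,v_s$. This holds for the lifts of the $w_j$ and of their average-free parts, because $s'q_j$ divides $q!$ whenever $s'\le m_j$.

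Put $\dot v=r\partial_rv-\beta v$ and
\begin{align*}
\cP(v)&=r^{-2\beta-2}\big(2\beta|\dot v|^2+r^2|D_yv|^2\big),\\
\cJ(v)&=r^{-2\beta-2}\Big(\tfrac12\big(|\partial_\theta v|^2-\beta^2|v|^2+r^2|D_yv|^2-|\dot v|^2\big)\,x,\ -r^2\,\dot v\cdot D_yv\Big).
\end{align*}
For $\phi=\phi(r,y)\in C_c^1(U)$ we have
\begin{equation}\label{ident}
\int\phi\,\cP(v)=-\int\cJ(v)\cdot D\phi .
\end{equation}
To see this, take the second identity of \eqref{var} with the field $\phi r^{-2\beta}(x,0)$, subtract $\beta$ times the first with $\zeta=\phi r^{-2\beta}$, and use $2\int\phi\,r^{-2\beta-2}v\cdot\dot v=-\int r^{-2\beta-1}|v|^2\partial_r\phi$. This is a weighted form of the computation in \cite[Theorem 7.2]{KW2}.

For a $C^2$ function $f:\C^m\to\R$ with $|D^2f|\le2$, define a.e.\ on $U$
\[
\mathfrak m_f(r,y)=\sum_{l=1}^sf(c_l),\qquad c_l=\frac{r^{-\beta}}{\pi q!}\oint v_l\,e^{-i\beta\theta}\,d\theta .
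\]
If $v_l=\Re(cz^\beta)$, then $c_l=c$. Let $L=\Div(r^{2\beta+1}\nabla\,\cdot\,)$.

\begin{lemma}\label{lem:torus}
Let $U'\Subset U$ be open. There is $C$, independent of $v$ and $f$, such that for $\phi\in C_c^2(U')$
\[
\int_{U'}\Big|\oint\big(|\partial_\theta v|^2-\beta^2|v|^2\big)d\theta\Big|\,dr\,dy\le C\int_{T_U}\cP(v),\qquad
\Big|\int\mathfrak m_f\,L\phi\,dr\,dy\Big|\le C\|\phi\|_{C^2}\int_{T_U}\cP(v).
\]
\end{lemma}

\begin{proof}
By a partition of unity we may take $U'$ and $U$ to be concentric balls. We use induction on $s$, with a splitting argument of the kind used in \cite{DS,Wic}.

If $s=1$, write $v=r^\beta\sum_\nu g_\nu(r,y)e^{i\nu\theta}$ with $\nu\in\frac1{q!}\mathbb Z$. Then $Lg_\nu=(\nu^2-\beta^2)r^{2\beta-1}g_\nu$, and $\int\cP(v)$ is comparable to $\sum_\nu\int_U|\nabla g_\nu|^2$. For $\nu\neq\pm\beta$ we have $|\nu^2-\beta^2|\ge q!^{-2}$. Multiplying the equation by $\zeta^2\bar g_\nu$, with $\zeta$ a cutoff function, and absorbing, we get
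\[
|\nu^2-\beta^2|\int_{U'}|g_\nu|^2\le C\int_U|\nabla g_\nu|^2 .
\]
Summing gives the first estimate. Since $c_1=2g_\beta$ satisfies $Lc_1=0$, we have $|L(f(c_1))|\le C|\nabla c_1|^2$. This gives the second.

Let $s>1$, and fix a ball $U''$ with $U'\Subset U''\Subset U$. We claim that there is $\e>0$ such that, if
\begin{equation}\label{dich}
\int_{T_U}\cP(v_f)<\e\int_{T_U}|v_f|^2,
\end{equation}
then on $T_{U''}$ the function $v$ is a sum of functions of the same kind with fewer values. Indeed, consider a sequence with $\int_{T_U}|v_f^k|^2=1$ and $\int_{T_U}\cP(v^k_f)\to0$. The gradient of $r^{-\beta}(\oint|v_f^k|^2)^{1/2}$ tends to zero in $L^2(U)$. By the Poincar\'e inequality, a subsequential limit $v^\infty$ of the $v_f^k$ is therefore nonzero. Also $r^{-\beta}v^\infty$ depends only on $\theta$, so $v^\infty$ is regular by (F4). Its branches over $\theta\in\R$ are thus pairwise identical or disjoint, and they are not all identical because $v^\infty$ is average-free. They are periodic, since each is uniformly close on some circle to a periodic branch of $v_f^k$. By uniform convergence, $v^k$ splits on $T_{U''}$ for large $k$. This proves the claim.

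If \eqref{dich} holds, apply the inductive hypothesis to the summands. If it fails, then by (F2) the $W^{1,2}(T_{U'})$ norm of $v_f$ is at most $C(\int_{T_U}\cP(v_f))^{1/2}$. A quadratic expression in $v$ is $s$ times that of $v_a$ plus that of $v_f$. Also $|\mathfrak m_f(v)-s\,\mathfrak m_f(v_a)|\le C\oint|v_f|^2$ by Taylor's formula. So both estimates follow from the case $s=1$.
\end{proof}

The first estimate implies that, for functions $\phi\in C^1_c(U')$ and $\phi'$ of $(r,y)$,
\begin{equation}\label{flux}
\Big|\int\phi'\,\cJ(v)\cdot D\phi\Big|\le C\,\sup|\phi'|\,\sup|r\nabla\phi|\int_{T_U}\cP(v).
\end{equation}
The constant is unchanged by dilations and by translations in $y$.

\subsection{Summability over a sawtooth region}
For the rest of this section, $K$ is an admissible set of small diameter on which the conclusion of Corollary \ref{cor:eps} holds. Put
\[
\Theta(Z,\rho)=1+\sup_{\rho\le s\le\rho_0}s^{-\sigma}E(Z,s).
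\]
By Corollary \ref{cor:eps}, for every $\epsilon>0$,
\begin{equation}\label{slow}
\Theta(Z',s)\le C_\epsilon(\rho/s)^\epsilon\,\Theta(Z,\rho)\qquad\text{if }Z,Z'\in K,\ s+|Z-Z'|\le\rho\le\rho_0 .
\end{equation}
Let $\pi:\R^n\to\R^d$ be the projection onto the plane over which $K$ is a graph. For $Z\in K$ define $\Pi_Z(X)=(|X-X_Z|,\pi X_Z)$, where $X_Z$ is the point of $Z+S_Z$ nearest to $X$. Up to an affine change of $y$ which is nearly an isometry, $\Pi_Z$ is the map $X\mapsto(r,y)$ in coordinates at $Z$. We write $\cP_Z$ and $\cJ_Z$ for $\cP(w_f)$ and $\cJ(w_f)$ computed in those coordinates. Being summed over all sheets, they are defined on subsets of $\R^n$.

Decompose $\mathbb H$ into the cubes $Q=[\ell_Q,2\ell_Q]\times I_Q$, where $I_Q$ is a dyadic cube of side $\ell_Q$. Write $Q\sim Q'$, and call the cubes neighbours, if they intersect. Let $Q^*\Subset Q^{**}$ be open dilates of $Q$ by factors so close to $1$ that the dilates of non-neighbours are disjoint. Let $\{\phi_Q\}$ be a partition of unity with $\phi_Q\in C_c^\infty(Q^*)$ and $|\nabla^k\phi_Q|\le C_k\ell_Q^{-k}$. Fix a small $\ell_0$ and set
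\[
\cW=\{Q:\ \ell_Q\le\ell_0,\ \dist(I_Q,\pi K)\le10n\,\ell_Q\}.
\]
For $Q\in\cW$ choose $Z_Q\in K$ with $\pi Z_Q$ nearest to $I_Q$, and put
\[
\Theta_Q=\Theta(Z_Q,\ell_Q),\qquad P_Q=\int_{\Pi_{Z_Q}^{-1}(Q^{**})}\cP_{Z_Q}.
\]
By Lemma \ref{lem:graph} and (F2), $w_f$ is defined over the dilates of $Q$ and of its neighbours, and there
\begin{equation}\label{size}
\ell_Q^{n}\sup|w_f|^2+\ell_Q^2\int|Dw_f|^2\le C\,\Theta_Q^2\,\ell_Q^{n+2\beta}.
\end{equation}
For a family $\mathcal F$ of cubes, let $\partial\mathcal F$ consist of its members that have a neighbour outside $\mathcal F$. Apart from finitely many, the cubes of $\partial\cW$ satisfy $\ell_Q\le\dist(I_Q,\pi K)\le10n\ell_Q$. Their bases $I_Q$ therefore have bounded overlap, and
\begin{equation}\label{edge}
\sum_{Q\in\partial\cW}\ell_Q^d<\infty .
\end{equation}

\begin{lemma}\label{lem:carl}
$\sum_{Q\in\cW}\Theta_Q^{-2}P_Q<\infty$.
\end{lemma}

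\begin{proof}
Let $\mathsf d(Q,Q')$ be the least number of steps between neighbours needed to go from $Q$ to $Q'$. Since $\ell_{Q'}+|Z_Q-Z_{Q'}|\le C2^{\mathsf d(Q,Q')}\ell_Q$, the estimate \eqref{slow} gives $\Theta_Q\le C_\epsilon2^{\epsilon\mathsf d(Q,Q')}\Theta_{Q'}$. So the weights
\[
a_Q=\inf_{Q'\in\cW}4^{\epsilon\mathsf d(Q,Q')}\Theta_{Q'}^{-2}
\]
satisfy $C_\epsilon^{-2}\Theta_Q^{-2}\le a_Q\le\Theta_Q^{-2}$, and $|a_Q-a_{Q'}|\le4\epsilon\,a_Q$ for neighbours. Here $\epsilon\in(0,1)$ will be chosen below, and $C$ does not depend on it.

Composing the partition of unity with $\Pi_{Z_Q}$, put
\[
A_Q=\int\phi_Q\,\cP_{Z_Q},\qquad B_{Q,Q'}=\int\phi_{Q'}\,\cJ_{Z_Q}\cdot D\phi_Q .
\]
By \eqref{flux} and \eqref{size}, $A_Q+|B_{Q,Q'}|\le CP_Q\le C\Theta_Q^2\ell_Q^d$. By \eqref{ad1}, the axes attached to neighbouring cubes differ by $O(\ell_Q^\mu)$ at scale $\ell_Q$, while $w_f$ does not depend on the base point. So replacing $Z_Q$ by the base point of a neighbour changes these integrals by $O(\Theta_Q^2\ell_Q^{d+\mu})$. If all neighbours of $Q$ are in $\cW$, we obtain
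\begin{gather*}
A_Q=-\sum_{Q'\sim Q}B_{Q,Q'},\qquad
\Big|\sum_{Q'\sim Q}B_{Q',Q}\Big|\le C\Theta_Q^2\ell_Q^{d+\mu},\\
P_Q\le\sum_{Q'\sim Q}A_{Q'}+C\Theta_Q^2\ell_Q^{d+\mu}.
\end{gather*}
The first relation is \eqref{ident}. The other two hold because $\sum_{Q'\sim Q}\phi_{Q'}=1$ on $Q^{**}$.

Let $\mathcal F=\{Q\in\cW:\ell_Q\ge\ell_1\}$. The sum of $\ell_Q^d$ over the cubes of $\cW$ of any one size is bounded. With \eqref{edge}, this shows that $\sum_{\partial\mathcal F}\ell_Q^d+\sum_{\mathcal F}\ell_Q^{d+\mu}\le C$, independently of $\ell_1$. Hence, with all sums taken over $\mathcal F$,
\[
\sum_Qa_QP_Q\le C\sum_Qa_QA_Q+C\le C\Big|\sum_{Q\sim Q'}(a_Q-a_{Q'})B_{Q,Q'}\Big|+C\le C\epsilon\sum_Qa_QP_Q+C .
\]
Choose $\epsilon$ with $C\epsilon\le1/2$, and let $\ell_1\to0$.
\end{proof}

\subsection{The coefficients of degree $\beta$}
Fix a density point $Z$ of $K$ and use coordinates at $Z$. Regard the cubes as subsets of the $(r,y)$ half-space by means of $\Pi_Z$. Put $\Theta(\rho)=\Theta(Z,\rho)$ and
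\[
R_Q=\ell_Q+|Z-Z_Q|,\qquad \cW_Z=\{Q\in\cW:\ \ell_Q\ge R_Q^{1+\mu/2}\},\qquad \eta=\sum_{Q\in\cW_Z}\phi_Q .
\]
Then $\eta(\rho\,\cdot)\to1$ locally uniformly on $\mathbb H$ as $\rho\to0$.

Let $Q\in\cW_Z$ and $R_Q\le C\rho$, with $\rho$ small. Apply Lemma \ref{lem:graph} with $Z'=Z_Q$ and with the two scales comparable to $R_Q$ and $\ell_Q$. Its hypothesis holds, and its error terms are at most $CE\ell_Q^\alpha$, because $R_Q^2E\le CR_Q^{2+\mu}\le C\ell_Q^2$. Moreover $E\le C\Theta(\rho)\rho^\sigma$ by \eqref{ad2}. So $u=\varphi^{(Z)}+w$ over $Q^{**}$, and the decomposition $w_a=w^\perp+\Lambda\cdot D_x\varphi$ satisfies there
\begin{equation}\label{avgsize}
\ell_Q^{-\alpha}\big(|w^\perp|+\ell_Q|Dw^\perp|\big)+\rho^{-1}|\Lambda|+|\nabla\Lambda|\le C\,\Theta(\rho)\rho^\sigma .
\end{equation}

Fix a nonzero $\kappa\in C_c^\infty((\frac12,1))$ with $\kappa\ge0$, and put $\kappa_\rho=\rho^{-n-2\beta}\kappa(|X|/\rho)$. For $H\in\mathfrak H$, and for $\mathfrak m_f$ formed from the average-free part of $w_j$, define
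\[
I_H(\rho)=\int\eta\,\kappa_\rho\,w_a\cdot H\,dX,\qquad I_{f,j}(\rho)=\int\eta\,\kappa_\rho\,\mathfrak m_f\,r^{2\beta+1}dr\,dy .
\]

\begin{lemma}\label{lem:coef}
For $\cH^d$ a.e.\ $Z\in K$ there are numbers $\e(\rho)$, summable over the small dyadic $\rho$, such that
\[
|I_H(\rho)-I_H(\rho/2)|\le C_H\,\e(\rho)\Theta(\rho),\qquad|I_{f,j}(\rho)-I_{f,j}(\rho/2)|\le C_f\,\e(\rho)\Theta(\rho)^2 .
\]
\end{lemma}

\begin{proof}
Let $\nu=\min\{\alpha,1\}$, and define
\[
b_Q=\frac{P_Q}{\Theta_Q^2\ell_Q^d}+R_Q^{\mu/2}+\mathbf 1_{\partial\cW_Z}(Q),\qquad
\e(\rho)=\sum_{Q\in\cW_Z,\ R_Q\le C\rho}b_Q\Big(\frac{\ell_Q}\rho\Big)^{d+\nu}.
\]
Summability of $\e$ follows from $\sum_{\cW_Z}b_Q(\ell_Q/R_Q)^{d+\nu}<\infty$, which we check first. We have $\int_K(\ell_Q/R_Q)^{d+\nu}d\cH^d(Z)\le C\ell_Q^d$. So by Lemma \ref{lem:carl} and \eqref{edge}, the first term of $b_Q$ and the cubes of $\partial\cW$ give finite sums for a.e.\ $Z$. The other cubes of $\partial\cW_Z$ have $\ell_Q\le CR_Q^{1+\mu/2}$, so those with $R_Q$ comparable to a dyadic number $R$ contribute at most $CR^{\nu\mu/2}$. The second term of $b_Q$ similarly contributes at most $CR^{\mu/2}$.

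Let $G=G(R)$, $R=|X|$, solve $G''+(n-1+2\beta)G'/R=\kappa_\rho-\kappa_{\rho/2}$ with $G=0$ for $R\ge\rho$. The right side has zero integral against $R^{n-1+2\beta}$. Hence $G$ is constant near $0$, and $|D^kG|\le C\rho^{-d-2\beta-k}$. We have
\[
LG=r^{2\beta+1}(\kappa_\rho-\kappa_{\rho/2}),\qquad\Delta(GH)=(\kappa_\rho-\kappa_{\rho/2})H .
\]
The bounds below show that the sums over $Q$ which follow converge absolutely.

First,
\[
I_{f,j}(\rho)-I_{f,j}(\rho/2)=\sum_{Q\in\cW_Z}\int\mathfrak m_f\,L(\phi_QG)+\int\mathfrak m_f\,\big(\eta LG-L(\eta G)\big).
\]
At scale $\ell_Q$, the axes through $Z$ and $Z_Q$ differ by $O(R_Q^{1+\mu}/\ell_Q)=O(R_Q^{\mu/2})$. So the integral of $\cP_Z$ over a dilate of $Q$ lying between $Q^*$ and $Q^{**}$ is at most $Cb_Q\Theta_Q^2\ell_Q^d$. By Lemma \ref{lem:torus} and scaling, the term of the sum corresponding to $Q$ is at most $Cb_Q\Theta_Q^2(\ell_Q/\rho)^{d+2\beta}$. The last integrand is supported in the cubes $Q^*$ with $Q\in\partial\cW_Z$. Each of these contributes an amount with the same bound, since $|\mathfrak m_f|\le C_f\Theta_Q^2$ by \eqref{size}. Now \eqref{slow}, with $2\epsilon\le2\beta-\nu$, gives the estimate for $I_{f,j}$.

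Next, Green's formula gives
\[
I_H(\rho)-I_H(\rho/2)=\int D\eta\cdot\big(GH\cdot Dw_a-w_a\cdot D(GH)\big),
\]
and again only $\partial\cW_Z$ contributes. If $H\in\mathfrak H^\perp$, we may replace $w_a$ by $w^\perp$, since $\eta$ and $G$ do not depend on $\theta$. As $|H|+\ell_Q|DH|\le C\ell_Q^\alpha\rho^\sigma$, by \eqref{avgsize} each cube contributes at most $C\Theta(\rho)(\ell_Q/\rho)^{d+2\alpha}$. If $H=\Lambda_0\cdot D_x\varphi\in\mathfrak H^\top$ is nonzero, then $\sigma=1$, $\alpha\ge1$ and $\Lambda_0$ is quadratic. After integration in $\theta$ the terms containing derivatives of $D_x\varphi$ cancel, and the integrand is bounded by
\[
Cr^{2\alpha-2}|\nabla\eta|\big(|G\Lambda_0||\nabla\Lambda|+|\Lambda||\nabla(G\Lambda_0)|\big).
\]
So each cube contributes at most $C\Theta(\rho)(\ell_Q/\rho)^{d+2\alpha-1}$. In both cases the exponent is at least $d+\nu$.
\end{proof}

\section{A priori estimates: Part II}\label{sec:II}

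In this section and the next, $q=2$. We regard average-free two-valued functions as maps into $\R^m/\pm$, and write $|a\ominus b|=\min\{|a-b|,|a+b|\}$. The cylindrical minimizers are the functions $\pm\Re(cz^\alpha)$ with $2\alpha\in\mathbb N$ and $c\cdot c=0$ (Lemma \ref{lem:iso}). We assume $\alpha\ge1$; the case $\alpha=1/2$ is treated in Section \ref{sec:proofs}. Write $\R^m=\C\times\R^{m-2}$ and $v=(v_1,v')$, and let $\partial=\partial_z$, $\bar\partial=\partial_{\bar z}$. Put
\[
c^0=(1,-i,0,\dots,0),\qquad\varphi=\Re(c^0z^\alpha)=(z^\alpha,0).
\]

\subsection{A class of curved models}
Given $\gamma:\R^d\to\R^2=\C$, let $\nu_1,\nu_2$ be the orthonormal frame obtained by the Gram--Schmidt process from the normals $(e_i,-D\gamma_i)$ of its graph. Let
\[
F(x,y)=(\gamma(y),y)+x_1\nu_1(y)+x_2\nu_2(y).
\]
In the coordinates given by $F$, the Dirichlet integral is
\begin{equation}\label{fermi}
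\int\big(|D_xu|^2+g^{kl}\,\nabla_ku\cdot\nabla_lu\big)J\,dx\,dy,\qquad\nabla_k=\partial_{y_k}-\omega_k(y)\partial_\theta .
\end{equation}
Here $\omega_k=\partial_{y_k}\nu_1\cdot\nu_2$. The coefficients $g^{kl}$, $J$ and $\omega_k$ depend analytically on $(x,D\gamma,D^2\gamma)$, and equal $\delta^{kl}$, $1$ and $0$ when $\gamma=0$.

Fix $N\ge1$, and fix a holomorphic chart $\mathbf c$ of the cone $\{c\cdot c=0\}$, defined near $0\in\C^{m-1}$, with $\mathbf c(0)=c^0$. A \emph{parameter} is a triple $p=(\gamma(y),b(y),a_1(z,y))$ of polynomials of degrees at most $N+1$, $N$, $N-1$, with values in $\C$, $\C^{m-1}$, $\C^m$. Let $|p|$ be the sum of the moduli of the coefficients. If $|p|$ is small, Lemma \ref{lem:model} provides an analytic function
\[
a(z,\bar z,y)\equiv\mathbf c(b(y))+z\,a_1(z,y)\pmod{z\bar z}
\]
for which the \emph{model} $\Phi_p$, defined on $B_2$ by $\Phi_p\circ F=\pm J^{-1/2}\Re(az^\alpha)$, is harmonic off the graph of $\gamma$. We record two properties.

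(M1) By the uniqueness in Lemma \ref{lem:model}, translates and rescalings of models are models, as long as the parameters stay small. Call $p$ \emph{centred} if $\gamma(0)=0$. Give weight $k$ to the terms of degree $k+1$, $k$, $k-1$ in $\gamma$, $b$, $a_1$ respectively, and let $p^s$ be obtained by multiplying the terms of weight $k$ by $s^k$. For centred $p$ we have $s^{-\alpha}\Phi_p(s\,\cdot)=\Phi_{p^s}$, and $\Phi_{p^0}$ is the tangent function of $\Phi_p$ at $0$.

(M2) Since $\alpha\ge1$, we have $|\Phi_p\ominus\Phi_{p'}|\le C|p-p'|$. Off the axis $\Phi_p$ is smooth in $p$ near $p=0$, and its derivative at $0$ is the harmonic function
\[
\dot\Phi(\dot p)=\Re\big(\dot a\,z^\alpha-\alpha\,\dot\gamma(y)\,c^0z^{\alpha-1}\big).
\]
Here $\dot a(z,\bar z,y)$ is analytic and $\dot a(0,0,y)=D\mathbf c(0)\dot b(y)$. If $\dot\gamma=0$, then $\dot a(z,0,y)=D\mathbf c(0)\dot b(y)+z\dot a_1(z,y)$. In particular $\dot\Phi$ is injective. By (M1), it takes parameters of weight $k$ to homogeneous functions of degree $\alpha+k$.

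\subsection{An energy estimate relative to a model}
Define a real $m\times m$ matrix $\mathbb A(x,y)$, close to the identity, by
\[
\mathbb Av=\Re(av_1)+\mathbb A'(y)v'.
\]
Here $\mathbb A'$ is chosen, smoothly in $y$ and $p$, so that $\mathbb A(0,y)$ is a positive multiple $\varrho(y)$ of an orthogonal matrix. This is possible because $a\cdot a=0$ on the axis. For an average-free minimizer $u$ on $B_1$, define $v$ by $u\circ F=J^{-1/2}\mathbb Av$. Then $\Phi_p$ corresponds to $v=\pm\varphi$. Put
\[
\cD_xv=(\bar\partial v_1,D_xv'),\qquad\cD v=(\cD_xv,D_yv),\qquad\mathbf C_s=\{|x|<s,\ |y|<s\}.
\]

\begin{lemma}\label{lem:cacc}
If $|p|$ is small and $E=\|u\ominus\Phi_p\|_{L^2(B_1)}$, then $\int_{\mathbf C_{1/2}}|\cD v|^2\le CE^2$.
\end{lemma}

\begin{proof}
Put
\[
\cS v=(v,\ x\otimes D_xv),\qquad\cN v=(z\partial v_1-\alpha v_1,\ v',\ x\cdot D_xv-\alpha v).
\]
Then $\cN v$ is a linear function of $\cS v$, and $\cD\varphi=\cN\varphi=0$. The symbol $*$ denotes real bilinear expressions whose coefficients are smooth, uniformly in $p$.

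\emph{Step 1: the Lagrangian.} We write $\equiv$ for equality modulo $x$-divergences of quadratic functions of $v$, and modulo Jacobians $\partial f_1\bar\partial f_2-\bar\partial f_1\partial f_2$ with $f_1,f_2$ linear in $v$. The integrals of such terms are unchanged by the compactly supported deformations used below. For the Jacobians this follows from Stokes' theorem after cutting off where $|v|<\delta$; the error is at most $C\int_{\{|v|<2\delta\}}(|Dv|^2+|v|^2)$, which tends to zero. We claim that the integrand of \eqref{fermi} is $\equiv$ to
\begin{equation}\label{lagr}
\cL(v)=Q_1(\cD_xv)+Q_2(D_yv)+\cD_xv*\cN v+D_yv*\cS v+\cS v*\cS v,
\end{equation}
where the quadratic forms $Q_1$ and $Q_2$ have coefficients within $C|p|$, in $C^1$, of those of $4|\bar\partial v_1|^2+|D_xv'|^2$ and $|D_yv|^2$.

The terms of \eqref{fermi} containing $\nabla_k$ clearly have this form. With $U=\mathbb Av$, we have $J|D_x(J^{-1/2}U)|^2\equiv|D_xU|^2+v*v$. Write $a=c(y)+zc'(y)+O(r^2)$, and put $U_0=\mathbb A(0,y)v$ and $U_1=\Re(c'zv_1)$. Then
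\[
|D_xU|^2=|D_xU_0|^2+8\Re(\bar\partial U_0\cdot\partial U_1)+\cS v*\cS v,
\]
and $|D_xU_0|^2\equiv\varrho^2(4|\bar\partial v_1|^2+|D_xv'|^2)$. In the middle term,
\[
2\bar\partial U_0=c\,\bar\partial v_1+\bar c\,\overline{\partial v_1}+2\mathbb A'\bar\partial v',\qquad
2\partial U_1=c'\,\partial(zv_1)+\overline{c'}\;\overline{z\bar\partial v_1}.
\]
We have $\overline{\partial v_1}\,\partial(zv_1)\equiv z|\bar\partial v_1|^2$. Every other product is either quadratic in $\cD_xv$, or is, up to conjugation, a product of $\bar\partial v_1$ or $\bar\partial v'$ with $v_1$ or $z\partial v_1$. Modulo $\cD_xv*\cN v$ we may replace $z\partial v_1$ by $\alpha v_1$. Finally $v_1\bar\partial v_1\equiv0$, and $v_1\bar\partial v'\equiv-v'\bar\partial v_1$, which is of the type $\cD_xv*\cN v$. The factors $c,c',\mathbb A'$ do not depend on $x$, and $c'=O(|p|)$. This proves \eqref{lagr}.

\emph{Step 2: a deformation which fixes the model.} Let $\zeta=\zeta_1(r)\zeta_2(y)$ be a cutoff function equal to $1$ on $\mathbf C_{1/2}$ and supported in $\mathbf C_{3/5}$. Put
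\[
v_t(x,y)=e^{\alpha t\zeta^2}\,v(e^{-t\zeta^2}x,y).
\]
After a change of variables, $\frac d{dt}\big|_{t=0}\int\cL(v_t)=\int\cB(v)$, where $\cB$ is a quadratic form in $(v,Dv)$ with bounded coefficients supported in $\operatorname{spt}\zeta$. Minimality gives $\int\cB(v)=0$.

Consider the region $r<1/2$. There the deformation multiplies $\cD_xv$ by $e^{(\alpha-1)t\zeta^2}$, multiplies $\cS v$, $\cN v$ and $D_yv$ by $e^{\alpha t\zeta^2}$, and multiplies the volume by $e^{2t\zeta^2}$. It also adds to $D_yv$ a multiple of $t\zeta D\zeta\,\cN v$. Hence
\begin{equation}\label{Bform}
\cB(v)=\zeta^2Q(\cD v)+\zeta\,\cD v*\cN v+\zeta\,D_yv*\cS v+\cS v*\cS v\qquad(r<1/2),
\end{equation}
where $Q=2\alpha Q_1+(2\alpha+2)Q_2+O(|p|)$ is positive definite.

Since $\varphi_t=\varphi$, we have $\int\cB(\varphi)=0$. Let $V$ be a $W^{1,2}$ function which changes sign together with the branch of $\varphi$ and vanishes near the axis. Since $\Phi_p$ is harmonic, the associated bilinear forms satisfy
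\[
\int\cB(\varphi,V)=\frac d{dt}\Big|_{t=0}\int\cL(\varphi,V_t)=0 .
\]
By \eqref{Bform}, $|\cB(\varphi,V)|\le Cr^\alpha(\zeta|D_yV|+|\cS V|)$ for $r<1/2$. Cutting off in $r$ therefore extends this identity to all $V$ which are $W^{1,2}$ off the axis and have $D_yV,\cS V\in L^2$.

\emph{Step 3: conclusion.} Where $|v\ominus\varphi|<r^\alpha/2$, let $W=v-\varphi$, taking the branch of $v$ nearer to $\varphi$. Let $\mathbf G=\{|v\ominus\varphi|<r^\alpha/4\}$, and put
\[
\mathsf e=|W|^2+r^2|DW|^2\ \text{ on }\mathbf G,\qquad\mathsf e=|v|^2+r^2|Dv|^2+r^{2\alpha}\ \text{ off }\mathbf G .
\]
We claim that $\int_{\mathbf C_{3/5}}\mathsf e\le CE^2$. Cover by balls $B$ of radius a small multiple of $r$, whose doubles have bounded overlap. Suppose the mean of $|v\ominus\varphi|^2$ on $2B$ is below a small multiple of $r^{2\alpha}$. Then by (F3) we have $\frac32B\subset\mathbf G$, the difference $u-\Phi_p$ is harmonic there, and interior estimates give $\int_B\mathsf e\le C\int_{2B}|v\ominus\varphi|^2$. Otherwise the same inequality follows from (F2). This proves the claim.

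Take $V=\chi(|W|/r^\alpha)W$, where $\chi$ is smooth, equals $1$ on $[0,\frac14]$ and is supported in $[0,\frac12)$. Then $|D_yV|\le C|D_yv|$ and $|V|+r|DV|\le C(|v|+r|Dv|+r^\alpha)$. The function $\cB(v)-\cB(\varphi)-2\cB(\varphi,V)$ has integral zero. On $\mathbf G$ it equals $\cB(W)$, and $\cD W=\cD v$. By \eqref{Bform} and Young's inequality, on and off $\mathbf G$ alike, it is at least $C^{-1}\zeta^2|\cD v|^2-C\mathsf e$ for $r<1/2$. For $r\ge1/2$ it is at least $-C\mathsf e$. The lemma follows.
\end{proof}

\subsection{Non-concentration}
Let $K$ be admissible, let $K'$ be a core of $K$, and let $0\in K'$ be a density point of $K'$. After a rotation of $\R^n$ and a similarity of $\R^m$, the tangent function at $0$ is $\pm\varphi$. Put
\[
u_{Y,\rho}=\rho^{-\alpha}u(Y+\rho\,\cdot),\qquad E(Y,\rho;p)=\|u_{Y,\rho}\ominus\Phi_p\|_{L^2(B_1)}.
\]

\begin{lemma}\label{lem:comp}
Let $Y_k\in K'$ and let $Y_k,\rho_k,p_k\to0$. Put $u_k=u_{Y_k,\rho_k}$, and suppose that $E_k=E(Y_k,\rho_k;p_k)>0$. Along a subsequence, $(u_k-\Phi_{p_k})/E_k$ converges smoothly off the axis to a harmonic function $W$ with the monodromy of $z^\alpha$. The energy of $W$ in $B_{1/4}$ is finite, and
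\[
\limsup_{k\to\infty}E_k^{-2}\int_{B_{1/4}\cap\{r<\tau\}}|u_k\ominus\Phi_{p_k}|^2\le C\tau .
\]
\end{lemma}

\begin{proof}
Convergence off the axis is clear, since $u_k\to\pm\varphi$. Let $v$ correspond to $u_k$ and $p_k$, and put
\[
e(y)^2=\int_{|x|<1/2}\big(|v\ominus\varphi|^2+|\cD_xv|^2\big)(x,y)\,dx .
\]
By Lemma \ref{lem:cacc}, $\int_{|y|<1/2}e^2\le CE_k^2$. Call $y$ \emph{good} if $F(g,y)$ is a rescaled point of $K$ for some $g=g(y)$. The values of $y$ which are not good have measure $o(1)$, and $g=o(1)$. Convergence to tangent functions is uniform on $K$, so on good slices
\begin{equation}\label{slice}
\big|v\ominus((z-g)^\alpha,0)\big|\le o(1)\,|z-g|^\alpha .
\end{equation}

Fix a good slice on which $v\in W^{1,2}$. We first show that $|g|^\alpha\le Ce(y)$ if $\alpha>1$. By \eqref{slice}, the function $v_1(z-g)^{-\alpha}=1+o(1)$ is single-valued. Let
\[
\mathfrak c(t)=\frac1{2\pi i}\oint_{|z-g|=t}v_1(z-g)^{-\alpha}dz .
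\]
Then $\mathfrak c(|g|)=o(1)|g|$. Comparing $v_1$ with $z^\alpha$, we find $t\in(\frac14,\frac13)$ with $\mathfrak c(t)=\alpha g+O(e(y))$. By Stokes' theorem and the Cauchy--Schwarz inequality, $|\mathfrak c(t)-\mathfrak c(|g|)|\le Ce(y)|g|^{1-\alpha}$. Together these give $|g|^\alpha\le Ce(y)$.

If $\alpha>1$, the difference $v-\varphi$ is well defined for $|z|>C_1|g|$, with $C_1=C_1(\alpha)$. Let $V$ be this difference, cut off between $|z|=C_1|g|$ and $|z|=2C_1|g|$. If $\alpha=1$, then $v$ has a single-valued branch on the slice by \eqref{slice}, and we let $V=v-\varphi$. In both cases
\[
|v\ominus\varphi|\le|V|+Ce(y),\qquad\int_{|x|<1/2}|V|^2+|\cD_xV|^2\le Ce(y)^2 .
\]
Since $|D_xV_1|^2-4|\bar\partial V_1|^2$ is a Jacobian, integration by parts against a cutoff function gives $\int_{|x|<1/3}|D_xV|^2\le Ce(y)^2$. By the Sobolev inequality $\|V\|_{L^4(\{|x|<1/3\})}\le Ce(y)$, and so $\int_{|x|<\tau}|v\ominus\varphi|^2\le C\tau e(y)^2$.

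It remains to treat the other slices. By Lemma \ref{lem:cacc}, the function $y\mapsto\|(v\ominus\varphi)(\cdot,y)\|_{L^2(\{|x|<1/2\})}$ has $W^{1,2}$ norm at most $CE_k$. It therefore has $L^{s}$ norm at most $CE_k$ for some $s>2$. So these slices contribute $o(E_k^2)$, which proves the last assertion. The bounds for $D_xV$ on good slices and for $D_yv$ pass to the limit and show that $W$ has finite energy.
\end{proof}

By \eqref{sep}, the homogeneous terms of $W$ have degrees in $\alpha+\mathbb Z$. We write $\|W\|_s^2=s^{-n-2\alpha}\int_{B_s}|W|^2$.

\section{Excess decay lemmas}\label{sec:excess}

The first lemma is a three-scale argument of the type introduced by Simon \cite{Sim85}.

\begin{lemma}\label{lem:three}
There are $\e,C>0$ such that the following holds. Let $Y\in K'$, let $p$ be centred, and suppose that $|Y|+\rho+|p|<\e$ and $\Phi_{p^0}=\varphi^{(Y)}$. Then $E(Y,s\rho;p^s)\le Cs^{\mu/2}E(Y,\rho;p)$ for $0<s\le1$.
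\end{lemma}

\begin{proof}
Let $W$ be as in Lemma \ref{lem:comp}. Separating the degrees at most $\alpha$ from those at least $\alpha+1$, we get $\|W\|_\vartheta\le C\vartheta+\|W\|_{\vartheta^2}$ for $\vartheta<1/4$. Fix $\vartheta$ with $C\vartheta^{1-\mu/2}+\vartheta^{\mu/2}<1/2$, and put $e_i=\vartheta^{-i\mu/2}E(Y,\vartheta^i\rho;p^{\vartheta^i})$. By Lemma \ref{lem:comp} and contradiction, if $\e$ is small then
\[
e_{i+1}\le\tfrac12\max\{e_i,e_{i+2}\}\qquad\text{for all }i\ge0 .
\]
Also $e_i\to0$, because $E(Y,s)\le Cs^\mu$ and $|p^s-p^0|\le s|p|$. So $\max_{i\ge1}e_i$ is attained, and it is at most $e_0/2$.
\end{proof}

\begin{lemma}\label{lem:main}
There are $\vartheta\in(0,1)$ and $\e,C>0$, depending on $N$, such that the following holds. If $p$ is centred and $\rho+|p|<\e$, then there is a centred $\hat p$ with
\[
|\hat p-p|\le CE(0,\rho;p),\qquad E(0,\vartheta\rho;\hat p^{\,\vartheta})\le\vartheta^{N+1/2}E(0,\rho;p).
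\]
\end{lemma}

\begin{proof}
Take a sequence as in Lemma \ref{lem:comp} with $Y_k=0$ and $p_k$ centred. It suffices to prove the conclusion along a subsequence, with $\vartheta$ and $C$ independent of the sequence.

Let $|y'|<1/8$. Since $0$ is a density point of $K'$, there are $Y_k'\in K'$ with $Y_k'/\rho_k\to(0,y')$. If $y'=0$ we take $Y_k'=0$. Add an affine function to $\gamma_k$ so that its graph passes through $Y_k'/\rho_k$ with tangent plane $S_{Y_k'}$. Then add a constant to $b_k$ so that the model has tangent function $\varphi^{(Y_k')}$ at that point; this is possible by Lemma \ref{lem:iso}. The total change $\delta_k$ of the parameter tends to $0$. Pass to a subsequence along which
\[
\frac{(E_k,\delta_k)}{E_k+|\delta_k|}\longrightarrow(t,\delta).
\]
Apply Lemma \ref{lem:three} at $Y_k'$ and scale $\rho_k/2$ to the corresponding rescaling of $\Phi_{p_k+\delta_k}$. By (M2) the initial excess is at most $C(E_k+|\delta_k|)$. In the limit,
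\[
\int_{B_s(0,y')}|tW-\dot\Phi(\delta)|^2\le Cs^{n+2\alpha+\mu}\qquad(s<1/8).
\]
The function $\dot\Phi(\delta)$ consists of terms of degree $\alpha-1$ and $\alpha$ about $(0,y')$, and it vanishes only if $\delta=0$. Since $t+|\delta|=1$, it follows that $t>0$. So $W$ agrees with $\dot\Phi(\delta/t)$ up to and including degree $\alpha$ at $(0,y')$. In the expansion \eqref{sep} of $W$ we therefore have, for $y$ near $0$:
\begin{itemize}
\item $P_\nu(0,y)=0$ for $\nu<\alpha-1$;
\item $\Re(z^{\alpha-1}P_{\alpha-1}(0,y))=\Re(\lambda(y)c^0z^{\alpha-1})$, where $\lambda$ is complex-valued and $\lambda(0)=0$;
\item $P_\alpha(0,y)$ lies in the range of $D\mathbf c(0)$.
\end{itemize}

Let $W_N$ be the sum of the terms of $W$ of degree at most $\alpha+N$. Choose $\dot\gamma$ so that $-\alpha\dot\gamma$ is the Taylor polynomial of $\lambda$ of degree $N+1$. By (M2) we can then choose $\dot b$ and $\dot a_1$ so that $\dot\Phi(\dot p)$ and $W_N$ have the same functions $P_\nu(0,\cdot)$. Hence $\dot\Phi(\dot p)=W_N$. The parameter $\dot p$ is centred, and $|\dot p|\le C$ because $\dot\Phi$ is injective. Put $\hat p_k=p_k+E_k\dot p$. By Lemma \ref{lem:comp} and (M2),
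\[
E_k^{-1}E(0,\vartheta\rho_k;\hat p_k^{\,\vartheta})\longrightarrow\|W-W_N\|_\vartheta\le C\vartheta^{N+1}.
\]
It remains to choose $\vartheta<1/4$ with $C\vartheta^{1/2}<1$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{lem:adm} and Corollary \ref{cor:eps}, it suffices to treat a point $Z$ as in Lemma \ref{lem:coef}. By Lemmas \ref{lem:avg} and \ref{lem:free}, an entire blow-up with $\int_{B_R}|w|^2\le CR^{n+2\beta}$ for large $R$ satisfies
\begin{equation}\label{class}
w_a\in\mathfrak H,\qquad\text{the branches of }(w_j)_f\text{ are }\Re(c_{j,l}z^\beta),\quad l=1,\dots,m_j .
\end{equation}

We first show that $\Theta$ is bounded. Suppose that $\Theta(\rho)\to\infty$ as $\rho\to0$. Since $\Theta$ is monotone, Lemma \ref{lem:coef} gives $I_H=o(\Theta)$ and $I_{f,j}=o(\Theta^2)$ along dyadic scales. Choose $s_k\to0$ with $\Theta(s_k)=1+s_k^{-\sigma}E(Z,s_k)$, and dyadic $\rho_k\in[s_k,2s_k]$. Blow up at the scales $\rho_k$, with $E_k=\rho_k^\sigma\Theta(s_k)$. The limit $w$ is entire and satisfies \eqref{class}. It is nonzero by \eqref{origin}. By \eqref{nonconc},
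\[
\int\kappa_1\,w_a\cdot H=\lim_k I_H(\rho_k)/\Theta(s_k)=0\qquad\text{for all }H\in\mathfrak H,
\]
so $w_a=0$. Distinct branches of $(w_j)_f$ are disjoint off the axis, by (F4). So each branch of $(w_j^k)_f/E_k$ on a circle stays near a single branch of the limit, and its coefficient converges, locally uniformly, to the corresponding $c_{j,l}$. Take $f(c)=|c|^2$. Fatou's lemma and $I_{f,j}=o(\Theta^2)$ give $c_{j,l}=0$. Thus $w=0$, a contradiction.

So $\Theta$ is bounded, and by Lemma \ref{lem:coef} all $I_H$ and $I_{f,j}$ converge along dyadic scales. Blow up along any sequence of dyadic scales $\rho_k\to0$, with $E_k=\rho_k^\sigma$. The limit satisfies \eqref{class}. By \eqref{slow} and \eqref{size}, $|\mathfrak m_f|\le C(\rho/r)^{2\epsilon}$ on the support of $\eta\kappa_\rho$. Hence \eqref{nonconc} and dominated convergence give
\[
\int\kappa_1\,w_a\cdot H=\lim I_H,\qquad\sum_lf(c_{j,l})\int\kappa_1r^{2\beta+1}dr\,dy=\lim I_{f,j}.
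\]
As $H$ and $f$ are arbitrary, these numbers determine $w$. So the blow-up does not depend on the sequence; call it $\psi^{(Z)}$.

On $B_\rho\cap\{r>\tau\rho\}$ we now have $\G(u,\varphi^{(Z)}+\psi^{(Z)})=o(\rho^\beta)$ uniformly. On the rest of $B_\rho$ we use \eqref{nonconc} and then let $\tau\to0$. This proves the expansion for dyadic $\rho$, and hence for all $\rho$. Uniqueness holds because the sheets of $\varphi^{(Z)}$ are disjoint off the axis. The form of $\psi^{(Z)}$ follows from \eqref{class} and the description of $\mathfrak H$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\alpha\ge1$. It suffices to treat the point $0$ of Sections \ref{sec:II} and \ref{sec:excess}. Fix $N$. Start from $p_0=0$ at a small scale $\rho_1$, and use Lemma \ref{lem:main} to define $p_{i+1}=\hat p_i^{\,\vartheta}$. The excesses $E_i=E(0,\vartheta^i\rho_1;p_i)$ satisfy $E_i\le\vartheta^{i(N+1/2)}E_0$. Since $|p_{i+1}|\le|p_i|+CE_i$, the iteration can be continued indefinitely. All weights lie between $0$ and $N$. Therefore $p_i^{\vartheta^{-i}}$ converges to some $\bar p$, and
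\[
|\bar p^{\,\vartheta^i}-p_i|\le C\sum_{l\ge i}\vartheta^{(i-l)N}E_l\le C\vartheta^{i(N+1/2)}E_0 .
\]
By (M2), $E(0,s\rho_1;\bar p^{\,s})\le Cs^{N+1/2}$ for all $s\le1$.

Compare the parameters obtained for $N$ and for some $N'>N$, rescaled to a common scale. If they first differed in a weight $k\le N$, then by injectivity of $\dot\Phi$ the two models would differ at order $\alpha+k$. So they agree up to weight $N$.

Each model has the form $\pm\Re(a\zeta^\alpha)$, where $\zeta=z\circ F^{-1}$ and the factor $J^{-1/2}$ is now included in $a$. By scaling, the Taylor coefficients of $\zeta$ and $a$ of order at most $N$ depend only on the terms of the parameter of weight at most $N$. By Borel's lemma there are smooth functions $\zeta$ and $a$ with the limiting Taylor series. Then $\|u\ominus\Re(a\zeta^\alpha)\|_{L^2(B_s)}=O(s^N)$ for every $N$. Both functions are H\"older continuous, so the pointwise estimate follows.

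Now let $\alpha=1/2$. This is the least possible frequency at a singular point \cite[Section 2]{Kru}. By \cite[Theorem 1.5]{Kru}, near a point of this frequency the branch set is a real analytic $d$-dimensional submanifold. Let $\gamma$ be its graph function. Take as models the functions given by Lemma \ref{lem:model} for this fixed $\gamma$, suitably rescaled, with $a_0$ an arbitrary polynomial of degree at most $N$. The difference of $u$ and a model is now a finite energy harmonic function on the branched double cover, and we take its $L^2$ norm as the excess. The usual Caccioppoli inequality and Rellich's theorem replace Lemma \ref{lem:comp}. By \eqref{sep}, the part $W_N$ of any limit is itself a model with $\gamma=0$. So the last step in the proof of Lemma \ref{lem:main} applies directly, and the iteration above completes the proof.
\end{proof}

\begin{proof}[Proof of the Corollary]
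For $q=2$ the estimate follows from Theorem B. Let $q\ge3$, and consider a fraction in \eqref{beta}. If $q_j=q_0$, it exceeds $\alpha$ by at least $1/(sq_0)\ge1/q$. Otherwise $q_j=1$ and $s+q_0\le q$, and it exceeds $\alpha$ by at least $1/\operatorname{lcm}(s,q_0)$. This least common multiple is a product of coprime divisors of $s$ and $q_0$. Hence $\beta-\alpha\ge\mu_q$, and Theorem A gives the estimate.

Multi-valued holomorphic functions of $z$ are minimizers \cite{Alm,Spa}. They remain so when regarded as functions from $\R^n$ to $\R^m$. The two-valued function $z^{1/2}+z^{3/2}$ has remainder exponent exactly $1$ at every point of the axis. For $q\ge3$, the $q$-valued function $z^{1/q}+z^{2/q}$ has exponent exactly $1/q$. Finally, let $a,b$ be coprime with $a+b\le q<ab$, so that $a,b\ge2$. Choose positive integers $k,l$ with $la-kb=1$. The function
\[
\sum_{t^a=z}\llbracket t^k\rrbracket+\sum_{t^b=z}\llbracket t^l\rrbracket+(q-a-b)\llbracket0\rrbracket
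\]
is average-free and has $\alpha=k/a$. Its exponent is exactly $l/b-k/a=1/(ab)$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Since $\mu_q$ is nonincreasing in $q$, by induction it suffices to treat an admissible set $K\subset\Sigma_{u,q}$. By the Corollary, almost all of $K$ is covered by countably many compact subsets on which $E(Z,\rho)\le C\rho^{\mu_q}$ uniformly. On such a subset, \eqref{ad1} gives the hypotheses of Whitney's $C^{1,\mu_q}$ extension theorem \cite{Ste} for the graph function $g$ of $K$.

Let $q=2$. In Theorem B we have $|\Re(a\zeta^\alpha)|\ge C^{-1}|\zeta|^\alpha$ near $Z$, while $u$ vanishes on $K$. So at almost every point of $\pi K$, the restriction of $g$ to $\pi K$ has Taylor expansions of all orders. Remove a set of arbitrarily small measure. We may then assume that the remaining points form a core of $K$ and that, for each $N$, the expansions of order $N$ are uniform there. Let $y,y'$ be two nearby such points. Their Taylor polynomials differ by $O(|y-y'|^{N+1})$ on $\pi K\cap B_{2|y-y'|}(y)$, which fills at least half of this ball. Being polynomials of degree at most $N$, they obey the same bound on the whole ball, with the corresponding bounds for derivatives. These are Whitney's conditions of order $N$. As $N$ is arbitrary, the restriction of $g$ to the remaining points has a $C^\infty$ extension.
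\end{proof}

\appendix
\section{Two elementary lemmas}

The first lemma is a singular Goursat problem, solved by the classical method of successive approximation. In it $z$ and $\bar z$ are independent complex variables.

\begin{lemma}\label{lem:model}
Let $\alpha>0$. There are $R\ge8$ and $\e>0$ such that the following holds. Let the real components of $\gamma$ extend holomorphically to $\{|y|<2R\}\subset\C^d$ with supremum norm $\|\gamma\|<\e$. Let $a_0(z,y)$ be bounded and holomorphic on $\{|z|<8,\ |y|<R\}$. Then there is a unique holomorphic $a(z,\bar z,y)$ on $\{|z|,|\bar z|<4,\ |y|<R/2\}$ such that $a-a_0$ is divisible by $z\bar z$ and $(J^{-1/2}az^\alpha)\circ F^{-1}$ is harmonic off the graph of $\gamma$. It depends analytically on $(\gamma,a_0)$.
\end{lemma}

\begin{proof}
By \eqref{fermi}, conjugation by $J^{1/2}$ removes the first order $x$-derivatives from the Laplacian, other than those in $\partial_\theta$. So the equation is
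\[
4\partial\bar\partial(z^\alpha a)+z^\alpha\mathcal Ka=0 .
\]
Here $\mathcal K$ is a second order operator in $\partial_y$ and $z\partial-\bar z\bar\partial$. Its coefficients are holomorphic on $\{|z|,|\bar z|<8,\ |y|<R\}$ and within $C\|\gamma\|$ of those of $\Delta_y$. The problem is equivalent to $a=a_0-\frac14\mathcal I\mathcal Ka$, where
\[
\mathcal Ig=z\bar z\int_0^1\!\!\int_0^1s^\alpha g(sz,t\bar z,y)\,ds\,dt .
\]
The operator $\mathcal K$ preserves divisibility by $(z\bar z)^l$. On functions with this divisibility, $\mathcal I$ gains a factor $z\bar z$, and by Schwarz's lemma it has norm at most $64/(l+1)^2$. This gives uniqueness. To estimate $(\mathcal I\mathcal K)^ka_0$, halve the domain in $k$ equal steps. By Cauchy's estimates each application of $\mathcal K$ costs a factor $Ck^2(R^{-2}+\e)$. Hence
\[
\|(\mathcal I\mathcal K)^ka_0\|\le\big(C(R^{-2}+\e)\big)^k\frac{k^{2k}}{k!^2}\|a_0\|\le2^{-k}\|a_0\|
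\]
for large $R$ and small $\e$. So the Neumann series converges, uniformly also for complex $\gamma$.
\end{proof}

The second lemma is a case of a result of Micallef and White \cite{MW}. We include a short proof.

\begin{lemma}\label{lem:iso}
If $2\alpha\in\mathbb N$ and $\pm\Re(cz^\alpha)$ is a minimizer on $\R^n$, then $c\cdot c=0$.
\end{lemma}

\begin{proof}
The cross-section is minimizing on the unit disc. For small $t\in\C$, put $g=(z^{2\alpha}-t)^{1/2}$ and $c_t=c+\frac12\overline{tc}$. On the unit circle $g=z^\alpha-\frac t2\bar z^\alpha+O(|t|^2)$, so $\pm\Re(c_tg)=\pm\Re(cz^\alpha)+O(|t|^2)$ in $C^1$ of the circle. Correcting the boundary values therefore costs energy $O(|t|^2)$. Per sheet, $\int|g'|^2=\frac1{2i}\oint\bar g\,dg=\pi\alpha+O(|t|^2)$. So the energy of $\pm\Re(c_tg)$ per sheet is
\[
|c_t|^2\int|g'|^2=\pi\alpha\big(|c|^2+\Re(t\,c\cdot c)\big)+O(|t|^2).
\]
Minimality forces $c\cdot c=0$.
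\end{proof}

\end{document}
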